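\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Var}{\mathsf{Var}}
\newcommand{\Proj}{\mathsf{Proj}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Kb}{\mathbb{K}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Si}{\Sigma^{\infty}_{+}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\pf}{\mathrm{perf}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\BGL}{BGL}
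\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{construction}[definition]{Construction}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\begin{document}

\title[Summands of Zakharevich $K$-groups]{Quillen $K$-groups as summands of Zakharevich $K$-groups over any field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be any field, and let $\Oo$ be the integers, an order in a CM field, or more generally an order in a $\Qb$-algebra with a positive involution. We prove that $K_n(\Oo)$ is a direct summand of the Zakharevich $K$-group $K_n(\Var_k)$ for all $n\geq 1$, with no localisation. The splitting comes from an integral retraction of Postnikov sections. We also prove that $K_n(\Var_k)$ has rank $\max(|k|,\aleph_0)$ in every degree. The main tool is a derived motivic measure which detects automorphisms of non-uniruled varieties. Its construction does not use resolution of singularities.
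\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field. The Grothendieck ring $K_0(\Var_k)$ has a generator $[Y]$ for each $k$-variety, and a relation
\[ [Y]=[Z]+[Y\setminus Z] \]
for each closed subvariety $Z\subset Y$. Zakharevich \cite{zak} realised it as $\pi_0$ of a spectrum $K(\Var_k)$, with higher homotopy groups $K_n(\Var_k)$. The first classes of infinite order in these groups are due to Braunling and Groechenig \cite{bg}. Their main theorem concerns $k=\mathbb{C}$. It states that $K_n(\Zb)$ is a summand of $\pi_n$ of the localisation $K(\Var_k)[\Gm^{-1}]$ for $n\geq1$, and that there is a retraction of spaces after rationalising and passing to connective covers. They give a similar statement for CM orders, with an abelian variety inverted instead of $\Gm$, and deduce that $K_n(\Var_{\mathbb{C}})$ has infinite rank for odd $n\geq 3$. In this article we remove the localisation and all hypotheses on $k$, and we obtain integral retractions.

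Call a non-zero ring $\Oo$ a \emph{positive order} if its additive group is free of finite rank and $\Oo\otimes\Qb$ has an involution $*$ with $\Tr(xx^*)>0$ for $x\neq0$. Examples are $\Zb$, all orders in totally real or CM fields, integral group rings of finite groups, and the endomorphism ring of any non-zero abelian variety.

\begin{theorem}\label{intro1}
Let $k$ be any field and $\Oo$ a positive order.
\begin{enumerate}
\item For $n\geq1$, the group $K_n(\Oo)$ is a direct summand of $K_n(\Var_k)$.
\item For $n\geq 1$, the Postnikov section $\tau_{\leq n}\BGL(\Oo)^+$ is a retract of $\tau_{\leq n}\Omega^\infty K(\Var_k)$.
\item The rationalisation of the spectrum $K(\Oo)$ is a retract of that of $K(\Var_k)$.
\end{enumerate}
All three statements remain true after inverting $\Gm$.
\end{theorem}

This is contained in Theorem \ref{thm1}, which splits off the whole suspension spectrum of $\BGL_N(\Oo)$ for each $N$. That spectrum has much more homotopy than $K(\Oo)$, and we use this to determine the rank of every Zakharevich $K$-group.

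\begin{corollary}\label{introcor}
Let $k$ be any field and $\kappa=\max(|k|,\aleph_0)$. Then
\[ \dim_{\Qb}\big(K_n(\Var_k)\otimes\Qb\big)=\kappa\qquad\text{for all } n\geq0. \]
For $n\geq1$ and every finitely generated abelian group $P$, a direct sum of $\kappa$ copies of $P$ is a direct summand of $K_n(\Var_k)$.
\end{corollary}

See Corollary \ref{cor}. To our knowledge, no class of infinite order was known in any positive even degree. Classes of infinite order in positive degree are indecomposable in the sense of \cite[Section 7]{cwz}, so such classes exist in all positive degrees over all fields. For earlier indecomposable classes in degree one see \cite{zakpoint}.

The retractions in \cite{bg} come from the motivic realisations of \cite{bgn} and land in the $K$-theory of $\Oo\otimes\Qb$. We use a non-linear realisation instead. Write $L_U$ for the perfect closure of the function field of $U_{\bar k}$.

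\begin{theorem}\label{intro2}
Let $U$ be a geometrically irreducible $k$-variety such that $U_{\bar k}$ is not uniruled. Then the natural map $\Si B\!\Aut(U)\to\Si B\!\Aut(L_U/\bar k)$ factors through $K(\Var_k)$.
\end{theorem}

The full statement is Theorem \ref{thm2}. To prove it we take compactly supported cohomology of the Berkovich space of a variety, with coefficients in a sheaf of spectra. This is automatically additive, and the difficulty is to show that it is finite. By de Jong's theorem it suffices to treat finite quotients of smooth projective varieties, and these we contract to their generic point. A Dennis trace then extracts the automorphism groups.

On $\pi_0$ and in characteristic zero, this is a coarsening of the measure of Larsen and Lunts \cite{ll}, and its consequence for non-uniruled varieties is due to Liu and Sebag \cite{ls}. Corollary \ref{corK0} extends that consequence to characteristic $p$. The classifying spaces of birational automorphism groups enter the subject through Zakharevich's dimension filtration \cite{zakann}. Nanavaty \cite{nan} constructs derived measures from simplicial smooth projective varieties, and Annala, Satriano and Sundbo \cite{ass} construct new measures in characteristic $p$; both assume a form of resolution of singularities. Our use of localised categories and places follows Kahn and Sujatha \cite{ks}. The contraction is that of Berkovich \cite{berk} and Thuillier \cite{thu}, and Kerz and Saito \cite{kerz} have studied dual complexes of quotient singularities by such equivariant methods.

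If one variety is inverted, the truncation in Theorem \ref{intro1} can be dropped.

\begin{theorem}\label{intro3}
Let $A$ be a non-zero abelian variety over an algebraically closed field $k$ of characteristic zero. Then $\BGL(\End A)^+$ is a retract of $\Omega^\infty K(\Var_k)[A^{-1}]$.
\end{theorem}

This is a case of Theorem \ref{thm3}. We do not know whether the localisation and the truncation can be removed at the same time.

\section{Preliminaries}

\subsection{Conventions}
Varieties are reduced, separated and of finite type. We write $p$ for the characteristic exponent of $k$, so that in characteristic zero $p=1$ and perfection and Frobenius do nothing. Groupoids are regarded as spaces, and $\Bc^\times$ is the core of a category $\Bc$. For a variety $Z$, the spectrum $K(\Var_k)[Z^{-1}]$ is the telescope of the self-map $\times Z$.

\subsection{Zakharevich \texorpdfstring{$K$}{K}-theory and realisations}
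We use Campbell's model of $K(\Var_k)$ \cite{cam}. Let $\Var_+$ be the category of $k$-varieties in which a morphism $Y'\to Y$ is a proper morphism from an open subvariety of $Y'$ to $Y$. Its zero object is $\emptyset$. A closed subvariety $Z\subset Y$ gives a sequence $Z\to Y\to Y\setminus Z$ with composite zero. A \emph{realisation} is a functor $M$ from $\Var_+$ to a stable $\infty$-category $\Cc$ which preserves zero objects and sends these sequences to cofibre sequences.

\begin{construction}\label{const}
A realisation with values in a small $\Cc$ induces a map of spectra $K(\Var_k)\to K(\Cc)$, compatible with the canonical maps from $\Si\Var_k^\times$ and $\Si\Cc^\times$.
\end{construction}
\begin{proof}[Details]
An $n$-simplex of Campbell's $S$-construction is a flag $\emptyset=Y_0\subset\dots\subset Y_n$ of closed subvarieties together with the differences $Y_j\setminus Y_i$. This is a diagram in $\Var_+$ of the shape used in Waldhausen's $S$-construction, and $M$ carries it to an object of $S_n\Cc$, compatibly with the simplicial operators. The same holds for the iterated $S$-constructions, which give the deloopings. On $1$-simplices we get the stated compatibility. This is the $\infty$-categorical form of the weakly $W$-exact functors of \cite{cwz}.
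\end{proof}

\subsection{A trace to ind-objects}
Let $\Rc$ be a small category. For $X\in\Rc$ put
\[ h_X=\Rc(-,X),\qquad y_X=\Si\Rc(X,-)\in\Fun(\Rc,\Sp)^{\mathrm{op}}. \]
For a full subcategory $\Bc\subset\Rc$, let $\Cc(\Bc)$ be the stable subcategory generated by the $y_X$ with $X\in\Bc$. Let $\Gc(\Bc)$ be the groupoid of those presheaves of sets on $\Rc$ which are colimits of sequences $h_{X_0}\to h_{X_1}\to\cdots$ with $X_i\in\Bc$. A functor of pairs $(\Rc,\Bc)$ acts on $\Cc(\Bc)$ and $\Gc(\Bc)$ by left Kan extension. When $\Rc$ is a group, the next lemma is Waldhausen's splitting of stable homotopy from $A$-theory \cite{wald}.

\begin{lemma}\label{trace}
There is a map $K(\Cc(\Bc))\to\Si\Gc(\Bc)$, natural in $(\Rc,\Bc)$, whose restriction to $\Si\Bc^\times$ is induced by $X\mapsto h_X$.
\end{lemma}
\begin{proof}
By Yoneda's lemma the mapping spectrum from $y_X$ to $y_{X'}$ in $\Cc(\Bc)$ is $\Si\Bc(X,X')$. Topological Hochschild homology is unchanged on passing from a spectral category to the stable category it generates \cite{bm}. So the Dennis trace \cite[Section 10]{bgt} is a natural map
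\[ K(\Cc(\Bc))\longrightarrow \mathrm{THH}(\Cc(\Bc))\simeq\Si|N^{\mathrm{cyc}}\Bc|. \]
On $\Bc^\times$ it is the usual inclusion into the cyclic nerve, which closes up a chain of isomorphisms by the inverse of their composite.

An $n$-simplex $c$ of $N^{\mathrm{cyc}}\Bc$ is a cycle $X_0\to\dots\to X_n\to X_0$. Repeat it periodically to get a diagram indexed by $\mathbb{N}\times[n]$, ordered lexicographically, and let $h(c)\in\Gc(\Bc)$ be its colimit in presheaves. For $\alpha\colon[m]\to[n]$, the diagram of $\alpha^*c$ is the restriction of that of $c$ along the cofinal map $\id\times\alpha$. This gives isomorphisms $h(\alpha^*c)\cong h(c)$ compatible with composition. Thus $h$ is a functor from the category of simplices to $\Gc(\Bc)$, and defines a map $|N^{\mathrm{cyc}}\Bc|\to\Gc(\Bc)$. If $c$ comes from $\Bc^\times$, then $h_{X_n}\to h(c)$ is a natural isomorphism. This proves the assertion about $\Bc^\times$.
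\end{proof}

\section{Retracts from non-uniruled varieties}

Up to Theorem \ref{thm2} we assume that $k$ is algebraically closed. All fields are extensions of $k$.

\subsection{Varieties up to rational chains}
Two points of a projective scheme over an algebraically closed field are \emph{linked} if they are joined by a finite chain of images of $\Pb^1$. This does not depend on the choice of algebraically closed field. Being linked inside a fibre of a projective morphism is stable under specialisation. Indeed, over a discrete valuation ring a rational curve degenerates to a connected union of rational curves, as one sees by resolving the indeterminacy of the map from $\Pb^1$.

\begin{definition}
Let $\Proj$ be the category of projective $k$-schemes. Let $S$ be the class of surjective morphisms such that any two points of a geometric fibre are linked in that fibre. Let $\Rc=S^{-1}\Proj$ be the localisation, as an ordinary category.
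\end{definition}

For a presheaf of sets $\Fc$ on $\Rc$ and a field $F$, put
\[ \Fc(F)=\colim_{\Spec F\to Y,\ Y\in\Proj}\Fc(Y). \]
The colimit is filtered, because $\Proj$ has finite limits, and it commutes with filtered unions of fields. If $F$ is finitely generated, its integral projective models are cofinal.

A \emph{quotient variety} is a variety $W/G$, where $W$ is connected, smooth and projective and $G$ is a finite group of automorphisms.

\begin{theorem}[de Jong {\cite[Theorem 7.3]{dj}}]\label{dejong}
Every finitely generated extension of $k$ has a finite purely inseparable extension which is the function field of a quotient variety.
\end{theorem}

\begin{lemma}\label{fields}
Let $\Fc$ be a presheaf on $\Rc$.
\begin{enumerate}
\item Suppose $F$ is separably closed in $F'$, and $F'$ embeds over $F$ into $\bar F(t_1,\dots,t_m)$. Then $\Fc(F)\to\Fc(F')$ is bijective.
\item If $X$ is a quotient variety, then $\Fc(X)\to\Fc(k(X))$ is bijective.
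\end{enumerate}
\end{lemma}
\begin{proof}
(1) Passing to filtered unions, we may assume first that $F'/F$ is finitely generated, and then that $F/k$ is. By flattening \cite[5.2.2]{rg}, the flat morphisms $Y'\to Y$ are cofinal among morphisms from a model of $F'$ to a model of $F$. It suffices to show that they lie in $S$. The geometric generic fibre is irreducible and rationally dominated by $\Pb^m$, so a generic pair of its points is linked. By flatness $Y'\times_YY'$ is irreducible. Hence every pair of points of a fibre is a specialisation of the generic pair, and is linked.

(2) Write $X=W/G$. It suffices to show that every birational morphism $X'\to X$ of models lies in $S$. Let $W'$ be the closure of the graph of $W\dashrightarrow X'$. The map $W'\to X'$ is surjective and $G$-invariant, and $G$ is transitive on geometric fibres of $W\to X$. So each geometric fibre of $X'\to X$ is the image of one of $W'\to W$. That the latter are linked goes back to Murre \cite{murre}; we recall a proof.

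Let $w_1,w_2\in W'(\Omega)$ lie over $w\in W(\Omega)$, with $\Omega$ algebraically closed. Choose arcs in $W'(\Omega[[t]])$ through $w_1$ and $w_2$ whose generic points lie in the locus where $W'\to W$ is an isomorphism. Let $\gamma_1,\gamma_2$ be their images in $W$. In formal coordinates centred at $w$, the sum $\gamma_1(t_1)+\gamma_2(t_2)$ defines a map $\Spec\Omega[[t_1,t_2]]\to W$. It lifts to $W'$ after finitely many point blow-ups. The closed fibre of the blow-up is a point or a connected union of projective lines. It maps to the fibre over $w$, and its image contains $w_1$ and $w_2$.
\end{proof}

A \emph{perfect function field} is the perfect closure $L$ of a finitely generated extension of $k$. By Theorem \ref{dejong} and Lemma \ref{fields}, there is a quotient variety $X_L$ of dimension $\trdeg L$ with
\begin{equation}\label{XL}
\Fc(X_L)\cong\Fc(L)\quad\text{naturally in }\Fc.
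\end{equation}
By Yoneda's lemma, $X_L\in\Rc$ is functorial in $\Spec L$.

\subsection{Constructions from the theory of Berkovich spaces}
Give $k$ the trivial absolute value. A point $x$ of the Berkovich space $Y^\an$ of a variety $Y$ is a scheme point together with an absolute value, trivial on $k$, on its residue field $k(x)$. Let $\tilde k(x)$ be the residue field of the valued field $k(x)$. The space $Y^\an$ is locally compact and Hausdorff. Proper morphisms, open or closed immersions, and finite radicial surjections induce respectively proper maps, open or closed embeddings, and homeomorphisms \cite[Section 3.5]{berk}. If $Y$ is irreducible, let $\eta\in Y^\an$ be its generic point with the trivial absolute value, so that $\tilde k(\eta)=k(Y)$.

\begin{construction}
A presheaf $\Fc$ on $\Rc$ determines a sheaf of sets $\widetilde\Fc_Y$ on $Y^\an$ with stalks $\Fc(\tilde k(x))$. A morphism $g\colon Y'\to Y$ induces a map $g^{-1}\widetilde\Fc_Y\to\widetilde\Fc_{Y'}$, given on stalks by the inclusions of residue fields.
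\end{construction}
\begin{proof}[Details]
Consider an open $U\subset Y$, a morphism $f$ from $U$ to a product $P$ of projective spaces, a closed subscheme $T\subset P$, and $a\in\Fc(T)$. Each $x\in U^\an$ has a reduction $\tilde f(x)\in P(\tilde k(x))$. The set of $x$ with $\tilde f(x)\in T$ is defined by finitely many strict inequalities, so it is open. On it we have the \emph{basic section} $x\mapsto\tilde f(x)^*a\in\Fc(\tilde k(x))$.

Every point of $P(\tilde k(x))$ lifts to a morphism defined near the scheme point of $x$. So every element of $\Fc(\tilde k(x))$ lies on a basic section. Suppose the sections given by $(f,T,a)$ and $(f',T',a')$ agree at $x$. Then $(\tilde f(x),\tilde f'(x))$ lifts to a $\tilde k(x)$-point of a projective scheme $T''\to T\times T'$ on which $a$ and $a'$ agree. Embed $T''$ in $P\times P'\times P''$ over $P\times P'$, and lift the third coordinate of this point to a morphism $f''$. The two sections agree on the open neighbourhood of $x$ where $(f,f',f'')$ reduces into $T''$. Hence the basic sections make $\coprod_x\Fc(\tilde k(x))$ an \'etale space over $Y^\an$. Pullback along $g$ preserves basic sections.
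\end{proof}

The map $g^{-1}\widetilde\Fc_Y\to\widetilde\Fc_{Y'}$ is an isomorphism if $g$ is an immersion. By Lemma \ref{fields}(1), it is also one if $g$ is finite and radicial.

We use two standard facts about sheaves of spectra on locally compact Hausdorff spaces \cite{volpe}. An open-closed decomposition gives a fibre sequence of compactly supported sections. Pullback along $Z\times[0,r]\to Z$ induces an equivalence on global sections. We write $\Si\widetilde\Fc$ for the sheaf of spectra freely generated by $\widetilde\Fc$; this operation commutes with pullback.

\begin{proposition}\label{acyclic}
For a quotient variety $X$, restriction to $\eta$ is an equivalence
\[ \Gamma(X^\an,\Si\widetilde\Fc_X)\longrightarrow\Si\Fc(k(X)). \]
\end{proposition}
\begin{proof}
Elements of $\Fc(X)$ give global sections of $\widetilde\Fc_X$. So the map is surjective on homotopy groups, by Lemma \ref{fields}(2). We prove injectivity. Write $\pi\colon W\to X=W/G$ and $d=\dim W$.

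\emph{Step 1: generic points of balls.} Let $\Spec R\subset W$ be an affine open with \'etale coordinates $z_1,\dots,z_d$. Completion along the diagonal gives Taylor expansions
\[ R\otimes R\to R[[\xi_1,\dots,\xi_d]],\qquad f\mapsto\sum_\nu f_\nu\xi^\nu,\qquad \xi_i=1\otimes z_i-z_i\otimes1. \]
Let $\Omega$ be a complete valued field with valuation ring $\Omega^\circ$. Let $w\in W(\Omega)=W(\Omega^\circ)$, and choose the chart so that $w$ is a map $R\to\Omega^\circ$. Base change along $w$ expands $f\in\Omega\otimes R$ as a series $\sum f_\nu\xi^\nu$ with bounded coefficients in $\Omega$. For $0\leq r\leq1$, the formula
\[ |f|_{b(w,r)}=\sup_\nu|f_\nu|\,r^{|\nu|} \]
defines a multiplicative seminorm, hence a point $b(w,r)\in W_\Omega^\an$. It does not depend on the chart: a change of coordinates acts by an automorphism of $\Omega^\circ[[\xi]]$ preserving the ideal $(\xi)$, and this preserves the seminorm.

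Suppose $0<r<1$ and $\Omega$ is algebraically closed. The polynomials in $\xi$ are dense in $\Omega\otimes R$, so $b(w,r)$ has the same residue field as the Gauss norm of radius $r$ on $\Omega(\xi)$. This field is purely transcendental over the residue field $\widetilde\Omega$. It is generated by the reductions of the $\xi_i/c$ if $r=|c|$ for some $c\in\Omega$, and by those of the $\xi_i/\xi_1$ otherwise.

\emph{Step 2: the homotopy.} If $w$ induces $x\in W^\an$, let $\sigma(x,r)$ be the image of $b(w,r)$ under $(w,\id)\colon W_\Omega\to W\times W$. On the compact set of $x$ with $|R|_x\leq1$ we have
\[ |f|_{\sigma(x,r)}=\sup_\nu|f_\nu|_x\,r^{|\nu|}\qquad(f\in R\otimes R). \]
The ideal generated by the $f_\nu$ is generated by those with $|\nu|\leq n$, for some $n$. The supremum is then a maximum over $|\nu|\leq n$, so it is continuous in $(x,r)$. Finitely many such compact sets cover $W^\an$. Hence $\sigma\colon W^\an\times[0,1]\to(W\times W)^\an$ is continuous. It is $G$-equivariant, being independent of charts.

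We have $\pr_1\sigma(x,r)=x$, and $\sigma(-,0)$ is the diagonal. For $0\neq f\in R$, the Taylor coefficients of $1\otimes f$ generate the unit ideal, since $f$ has non-zero Taylor series at every closed point. Therefore $\pr_2\sigma(x,1)=\eta$.

The map $W^\an\to X^\an$ is a surjection of compact Hausdorff spaces whose fibres are the $G$-orbits. So $\sigma$ descends to a continuous map
\[ \bar\sigma\colon X^\an\times[0,1]\to(X\times X)^\an. \]
The composite $q=\pr_1\bar\sigma$ is the projection, and $H=\pr_2\bar\sigma$ is a homotopy from the identity to the constant map $\eta$.

\emph{Step 3: residue fields.} Let $x\in X^\an$, $r<1$ and $z=\bar\sigma(x,r)$. We claim that $\Fc(\tilde k(x))\to\Fc(\tilde k(z))$ is bijective. This is clear for $r=0$, so let $r>0$. Let $\Omega$ be the completed algebraic closure of the completion of $k(x)$. Then $\widetilde\Omega$ is an algebraic closure of $\tilde k(x)$. Lift $x\in X(\Omega)$ to $w\in W(\Omega)$. The point $z$ is the image of $b=b(w,r)$ under $\phi=(x,\pi)\colon W_\Omega\to X\times X$. By Step 1,
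\[ \tilde k(x)\subset\tilde k(z)\subset\tilde k(b)=\widetilde\Omega(t_1,\dots,t_m). \]
Any automorphism of $\widetilde\Omega$ over $\tilde k(x)$ lifts to an isometric automorphism $\tau$ of $\Omega$ over $k(x)$. Then $\tau(w)=g(w)$ for some $g\in G$. The $\tau$-semilinear automorphism of $W_\Omega$ given by $\tau$ and $g^{-1}$ preserves $w$, hence $b$, and it commutes with $\phi$. So the given automorphism of $\widetilde\Omega$ extends to an automorphism of $\tilde k(b)$ which fixes $\tilde k(z)$ pointwise. It follows that $\tilde k(z)\cap\widetilde\Omega$ is purely inseparable over $\tilde k(x)$. Lemma \ref{fields}(1) now proves the claim.

\emph{Step 4: conclusion.} The two projections give maps of sheaves
\[ H^{-1}\widetilde\Fc_X\longrightarrow\bar\sigma^{-1}\widetilde\Fc_{X\times X}\longleftarrow q^{-1}\widetilde\Fc_X. \]
By Step 3 the second is an isomorphism over $X^\an\times[0,1)$. Put $\Ec=\Si\widetilde\Fc_X$. Over $X^\an\times[0,1)$ we obtain a map $\psi\colon H^{-1}\Ec\to q^{-1}\Ec$, which is the identity over $X^\an\times\{0\}$.

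Let $\alpha\in\pi_n\Gamma(X^\an,\Ec)$ have zero germ at $\eta$. Then $\alpha$ vanishes on an open neighbourhood $V$ of $\eta$. By compactness there is $r<1$ with $H(X^\an\times\{r\})\subset V$. The class $\psi(H^*\alpha)$ on $X^\an\times[0,r]$ restricts to $\alpha$ at $0$ and to zero at $r$. By homotopy invariance $\alpha=0$.
\end{proof}

\subsection{The realisation}
For a variety $Y$, define $M(Y)\in\Fun(\Rc,\Sp)^{\mathrm{op}}$ by
\[ M(Y)(T)=\Gamma_c\big(Y^\an,\Si(\widetilde{h_T})_Y\big). \]
To see the functoriality, extend the pointed sheaf $(\widetilde{h_T})_{Y,+}$ by the base point to the one-point compactification of $Y^\an$. Then $M(Y)(T)$ is the spectrum of global sections of its suspension spectrum. A morphism in $\Var_+$ gives a continuous map of one-point compactifications together with a map of these pointed sheaves, strictly compatible with composition and natural in $T$. So $M$ is a functor on $\Var_+$. It is a realisation, by the open-closed fibre sequence, and it inverts finite radicial surjections.

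Let $U$ be irreducible, with perfect function field $L_U$. By \eqref{XL}, the stalk of $\widetilde{h_T}$ at $\eta$ is $\Rc(X_{L_U},T)$. Restriction to $\eta$ therefore defines an $\Aut(U)$-equivariant morphism
\[ \epsilon_U\colon y_{X_{L_U}}\to M(U). \]
Let $\Bc\subset\Rc$ be the full subcategory of quotient varieties, and $\Bc_d$ that of those of dimension at most $d$. Put $\Cc=\Cc(\Bc)$, $\Cc_d=\Cc(\Bc_d)$ and $\Gc=\Gc(\Bc)$. For a connected smooth projective $Z$, the functor $\times Z$ preserves $S$ and $\Bc$. We write $Z_!$ for the functors it induces by left Kan extension.

\begin{proposition}\label{finite}
\begin{enumerate}
\item If $\dim Y\leq d$, then $M(Y)\in\Cc_d$.
\item If $U$ is irreducible of dimension $d$, the cofibre of $\epsilon_U$ lies in $\Cc_{d-1}$. It is zero if $U$ is a quotient variety.
\item There is an equivalence of realisations $M(-\times Z)\simeq Z_!M$.
\end{enumerate}
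\end{proposition}
\begin{proof}
The last assertion of (2) is Proposition \ref{acyclic}. We prove the rest of (1) and (2) by induction on $d$, starting from $\Cc_{-1}=0$. For a dense open $U'\subset U$, the map $M(U)\to M(U')$ carries $\epsilon_U$ to $\epsilon_{U'}$, and its fibre $M(U\setminus U')$ lies in $\Cc_{d-1}$. So (2) holds for $U$ if and only if it holds for $U'$. It is also insensitive to finite radicial surjections. By Theorem \ref{dejong}, some dense open of $U$ receives such a surjection from a dense open of a quotient variety. This proves (2). Statement (1) follows, because after removing a closed subset of dimension less than $d$, the variety $Y$ is a disjoint union of irreducible ones.

(3) A point of $(Y\times Z)^\an$ has a reduction in $Z$. Sending $a\in\Rc(T',T)$ to $a\times\id_Z$ thus defines a map of sheaves $\pr_Y^{-1}\widetilde{h_T}\to\widetilde{h_{T\times Z}}$, as it preserves basic sections. Since $\pr_Y$ is proper, we get maps $M(Y)(T)\to M(Y\times Z)(T\times Z)$, natural in $Y$ and $T$. By adjunction they give a map $Z_!M(Y)\to M(Y\times Z)$ in $\Fun(\Rc,\Sp)$. For a quotient variety $Y$, both sides are $y_{Y\times Z}$. The map is then the identity, as it sends the section $\id_Y$ to the section $\id_{Y\times Z}$. Both sides are realisations which invert finite radicial surjections, so the induction above gives the general case.
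\end{proof}

Construction \ref{const} and Lemma \ref{trace} now give a map
\[ \nu\colon K(\Var_k)\to K(\Cc)\to\Si\Gc. \]

\subsection{Construction of the outgoing map}
It remains to recover a non-uniruled variety from its image in $\Rc$. Let $\mathsf{Pl}$ be the category of algebraically closed fields of finite transcendence degree over $k$, with $k$-places as morphisms. By the valuative criterion, each $Y\in\Proj$ is a functor on $\mathsf{Pl}$.

\begin{lemma}\label{test}
Let $\Theta$ be a functor from $\mathsf{Pl}$ to sets. Suppose that, for every $\Omega$, each element of $\Theta(\overline{\Omega(t)})$ fixed by $\Aut(\overline{\Omega(t)}/\Omega(t))$ comes from $\Theta(\Omega)$. Then $\Theta^\sharp(Y)=\operatorname{Nat}(Y,\Theta)$ is a presheaf on $\Rc$. For a perfect function field $L$, evaluation is an injection $\Theta^\sharp(L)\to\Theta(\bar L)^{\Aut(\bar L/L)}$.
\end{lemma}
\begin{proof}
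Let $Y'\to Y$ be in $S$. The maps $Y'(\Omega)\to Y(\Omega)$ are surjective, so it suffices to show that each $\phi\in\Theta^\sharp(Y')$ is constant on their fibres. Let $\gamma\colon\Pb^1_\Omega\to Y'$. The value of $\phi$ at the generic point of $\gamma$ is Galois invariant, so it comes from some $\theta\in\Theta(\Omega)$. For $c\in\Pb^1(\Omega)$ there is a place from $\overline{\Omega(t)}$ to $\Omega$ which is the identity on $\Omega$ and sends $t$ to $c$. Hence $\phi(\gamma(c))=\theta$ for all $c$, and $\phi$ takes equal values at linked points.

Any two elements of $\Theta^\sharp(L)$ are represented on a common integral $Y$ dominated by $\Spec L$. Every $\Omega$-point of $Y$ is the image of the given $\bar L$-point under a place. This proves injectivity.
\end{proof}

A perfect function field $L$ is \emph{non-uniruled} if every $k$-embedding $L\to\Omega(t)^\pf$, with $\Omega$ algebraically closed, has image in $\Omega$. This says that the varieties with perfect function field $L$ are not uniruled. The property passes to finite extensions. We write $\Aut(L)$ for the group of $k$-automorphisms of $\Spec L$.

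\begin{lemma}\label{detect}
Let $L$ be non-uniruled, and let $L'$ be a perfect function field.
\begin{enumerate}
\item If $X_L$ is a retract of $X_{L'}$ in $\Rc$, then $L$ embeds into $L'$.
\item If $X_L\cong X_{L'}$ and $\trdeg L'\leq\trdeg L$, then $L\cong L'$.
\item The homomorphism $\Aut(L)\to\Aut_\Rc(X_L)$ has a left inverse.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Theta_L(\Omega)=\Emb(L,\Omega)_+$ be the set of $k$-embeddings with a base point added. A place sends an embedding to the composite if it is finite on the image of $L$, and to the base point otherwise. As $L$ is non-uniruled, Lemma \ref{test} applies and gives an injection $\Theta_L^\sharp(L')\to\Emb(L,L')_+$.

This injection is bijective. Indeed, let $T$ be an integral projective variety with perfect function field $L$. There is an element of $\Theta_L^\sharp(T)$ which sends an $\Omega$-point over the generic point to the corresponding embedding, and all other points to the base point. Its pullbacks give all embeddings $L\to L'$. By \eqref{XL} we get
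\begin{equation}\label{emb}
\Theta_L^\sharp(X_{L'})=\Emb(L,L')_+ .
\end{equation}
A retraction as in (1) makes $\Emb(L,L)_+$ a retract of $\Emb(L,L')_+$. The latter therefore has more than one element, which proves (1).

Let $\mathcal{N}$ be the category of non-uniruled perfect function fields of transcendence degree $\trdeg L$, with $k$-embeddings as morphisms. These embeddings are algebraic, and a place is finite on a field if and only if it is finite on a given algebraic extension. Hence the pointed presheaf $\Theta_{L_1}^\sharp$ and the bijection \eqref{emb} are natural in $L_1\in\mathcal{N}$. In (2), the field $L'$ is algebraic over $L$ by (1), so it lies in $\mathcal{N}$. An isomorphism $X_L\cong X_{L'}$ then induces an isomorphism of functors $\Emb(-,L)\cong\Emb(-,L')$ on $\mathcal{N}$. By Yoneda's lemma this is an isomorphism $L\cong L'$. The construction respects composition and is left inverse to $L\mapsto X_L$. This proves (2) and (3).
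\end{proof}

\begin{theorem}\label{thm2}
Let $k$ be any field. There is a map of spectra
\[ \mu\colon K(\Var_k)\longrightarrow\bigvee_L\Si B\!\Aut(L), \]
with $L$ running over the isomorphism classes of non-uniruled perfect function fields over $\bar k$, which has the following properties.
\begin{enumerate}
\item Let $U$ be geometrically irreducible of dimension $d$. Restrict $\mu$ to $\Si B\!\Aut(U)$ and project to the summands with $\trdeg L\geq d$. The result is induced by $\Aut(U)\to\Aut(L_U)$ if $L_U$ is non-uniruled, and is null otherwise.
\item The map $\mu$ extends over $K(\Var_k)[\Gm^{-1}]$.
\end{enumerate}
\end{theorem}
\begin{proof}
By precomposing with $Y\mapsto(Y_{\bar k})_{\mathrm{red}}$ we may assume $k=\bar k$. By Lemma \ref{detect}(2), the presheaves $h_{X_L}$ lie in distinct components of $\Gc$. Define $\mu$ by composing $\nu$ with the projection onto these components, and then with the left inverses of Lemma \ref{detect}(3).

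(1) Apply additivity to the equivariant map $\epsilon_U$. By Proposition \ref{finite}(2), the map $\Si B\!\Aut(U)\to K(\Cc)$ is the sum of the map given by the action on $y_{X_{L_U}}$ and a map which factors through $K(\Cc_{d-1})$.

By Lemma \ref{trace}, the first term is sent to the map given by the action on $h_{X_{L_U}}$. By Lemma \ref{detect}(2),(3), this has the asserted projection. The second term is sent into $\Si\Gc(\Bc_{d-1})$. If $h_{X_L}$ belongs to $\Gc(\Bc_{d-1})$, its identity factors through a term of the defining sequence. Then $X_L$ is a retract of a quotient variety of dimension less than $d$, and $\trdeg L<d$ by Lemma \ref{detect}(1). So the second term has null projection.

(2) The projections $X\times\Pb^1\to X$ lie in $S$. Hence $M(-\times\Pb^1)\simeq M$ by Proposition \ref{finite}(3). The points $0,\infty\in\Pb^1$ give a cofibre sequence of realisations
\[ M\oplus M\to M(-\times\Pb^1)\to M(-\times\Gm). \]
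By additivity $\mu\circ(\times\Gm)\simeq-\mu$. So the maps $(-1)^j\mu$ define a map out of the telescope.
\end{proof}

Theorem \ref{intro2} follows. On $\pi_0$ we obtain the following.

\begin{corollary}\label{corK0}
Let $U,U'$ be geometrically irreducible varieties of the same dimension with $[U]=[U']$ in $K_0(\Var_k)$. If $U_{\bar k}$ is not uniruled, then $L_U\cong L_{U'}$ over $\bar k$.\qed
\end{corollary}

\section{Retracts from abelian schemes}

Let $k$ be any field, with prime field $k_0$. Fix a positive order $\Oo$ and $N\geq1$. We need non-uniruled varieties with a $\GL_N(\Oo)$-action such that $\Aut(L_U)$ retracts onto $\GL_N(\Oo)$. Powers of an abelian variety over $k$ do not suffice. One with endomorphism ring $\Oo$ need not exist, and perfection can enlarge the endomorphism ring. We therefore work in families.

\subsection{Constructions from non-archimedean uniformisation}
Put $\Kb=k_0((t))$. We recall the following from \cite[Chapter 6]{fvdp}. Let $\Lambda,\Lambda'$ be lattices of equal rank and $q\colon\Lambda\times\Lambda'\to\Kb^\times$ a bilinear map. Suppose there is a homomorphism $\iota\colon\Lambda\to\Lambda'$ such that $q(x,\iota x')$ is symmetric and its valuation is positive definite. Then $\Hom(\Lambda',\Gm)/\Lambda$ is an abelian variety over $\Kb$. Its endomorphisms, over $\Kb$ or any complete extension, are the pairs $(\alpha,\beta)\in\End\Lambda\times\End\Lambda'$ with $q(\alpha x,y)=q(x,\beta y)$. The next lemma uses the method of Oort and van der Put \cite{ovdp}.

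\begin{lemma}\label{av}
There is an abelian variety $B$ over $\Kb$ with $\End(B)=\End(B_{\bar\Kb}^\pf)=\Oo$.
\end{lemma}
\begin{proof}
Put $D=\Oo\otimes\Qb$. In the space $D^2$ of row vectors take the lattices $\Lambda=\Oo^2$ and $\Lambda'=(\Oo^*)^2$, where $\Oo^*$ is the image of $\Oo$ under the involution. A hermitian matrix $h\in M_2(D)$ gives a symmetric form $b_h(x,y)=\Tr(xhy^*)$, which is positive definite for $h$ near $1$. Choose a $\Qb$-basis $h_i$ of the hermitian matrices such that the $b_{h_i}$ are positive definite and integral on $\Lambda\times\Lambda'$. Choose multiplicatively independent $q_i\in tk_0[t]$, and set
\[ q(x,y)=\prod_iq_i^{\,b_{h_i}(x,y)}. \]
Taking $\iota$ to be multiplication by a suitable positive integer, we get an abelian variety $B$.

A pair $(\alpha,\beta)$ is an endomorphism exactly when $b_h(\alpha x,y)=b_h(x,\beta y)$ for all hermitian $h$. The case $h=1$ says that $\beta$ is the adjoint of $\alpha$. The other cases then say that $\alpha$ commutes with right multiplication by all hermitian matrices. These generate the algebra $M_2(D)$, so $\alpha$ is left multiplication by some $a\in D$, and $\beta=a^*$. The lattices are preserved if and only if $a\in\Oo$. Thus $\End(B)=\End(B_{\bar\Kb})=\Oo$.

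Let $\phi$ be an endomorphism of $B_{\bar\Kb}^\pf$. Multiplication by $p$ factors through Frobenius, so $a=p^e\phi$ lies in $\Oo$ for some $e$. Then $a$ kills $B(\bar\Kb)[p^e]\cong\Lambda/p^e\Lambda$. So $a\in p^e\Oo$ and $\phi\in\Oo$.
\end{proof}

An elliptic curve $E$ over an algebraically closed field, with $j$-invariant transcendental over $k_0$, has $\End(E)=\Zb$ and is ordinary if $p>1$. The last paragraph of the proof shows that $\End(E^\pf)=\Zb$.

\subsection{Construction of the incoming map}
Choose distinct $a_1,\dots,a_m\in\Kb\setminus k_0$, with $a_1=t$, such that $B$ and its endomorphisms are defined over $F_0=k_0(a_1,\dots,a_m)$. Choose $u\in\Kb$ transcendental over $F_0$. Fix a smooth projective geometrically connected curve $C$ over $k_0$ of genus at least $2$, with a rational point and a local parameter $f$ at that point. Choose a transcendence basis $z_i$ of $F_0(u)/k_0$ inside $tk_0[[t]]$. By Hensel's lemma there are $c_i\in C(\Kb)$ with $f(c_i)=z_i$. Let $F_1\subset\Kb$ be generated by $F_0(u)$ and the coordinates of the $c_i$. It is a regular extension of $k_0$. Put
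\[ F=\operatorname{Frac}(\bar k\otimes_{k_0}F_1). \]
The field $F$ is algebraic over the subfield generated by $\bar k$ and the $c_i$, and $u$ is transcendental over $\bar kF_0$.

Let $\lambda=(s,r)$, where $s\in k^\times$ and $r>1$ is an integer prime to $p$. Put $a_0=s$. List the polynomials
\[ u,\qquad u-a_i\quad(0\leq i\leq m),\qquad u^r-a_i\quad(0\leq i\leq m) \]
in this order as $P_1,\dots,P_{2m+3}$. Let $E_j$ be an elliptic curve over $k_0(a_0,\dots,a_m,u)$ with $j$-invariant $1/P_j$. Define
\[ A_\lambda=B^N\times\prod_jE_j^{\,n_j},\qquad n_j=N\dim B+j. \]
As $u$ varies, $E_j$ fails to have potentially good reduction exactly at the zeros of $P_j$. These zero sets are non-empty and pairwise distinct, while $B$ does not depend on $u$. So over $\bar F$ the $E_j$ are pairwise non-isogenous, and none is an isogeny factor of $B$. Hence
\begin{equation}\label{aut}
\Aut\big((A_\lambda)_{\bar F}^\pf\big)=\GL_N(\Oo)\times\prod_j\GL_{n_j}(\Zb),
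\end{equation}
and all these group automorphisms are defined over $k_0(a_0,\dots,a_m,u)$.

Spread out $A_\lambda$, with its $\GL_N(\Oo)$-action, to an abelian scheme over a $k$-variety with function field $\operatorname{Frac}(k\otimes_{k_0}F_1)$. Let $U_\lambda$ be the total space. It is a geometrically integral $k$-variety whose dimension does not depend on $\lambda$. The action gives the incoming map
\[ i_\lambda\colon\Si\BGL_N(\Oo)\to\Si B\!\Aut(U_\lambda)\to K(\Var_k). \]
Write $L_\lambda=L_{U_\lambda}=F(A_\lambda)^\pf$.

\begin{proposition}\label{rigid}
\begin{enumerate}
\item The field $L_\lambda$ is non-uniruled.
\item If $L_{(s,r)}\cong L_{(s',r')}$ over $\bar k$, then $r=r'$ and $s'=s^{p^e}$ for some $e\in\Zb$.
\item The homomorphism $\GL_N(\Oo)\to\Aut(L_\lambda)$ has a left inverse.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Consider a $\bar k$-embedding of $L_\lambda$ into $\Omega(x)^\pf$, with $\Omega$ algebraically closed and $x$ a variable. The curve $C$ contains no rational curve, so the $c_i$ become $\Omega$-points and $F$ is mapped into $\Omega$. The abelian variety $(A_\lambda)_\Omega$ contains no rational curve either, so all of $L_\lambda$ is mapped into $\Omega$.

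(2) Let $\rho\colon L_\lambda\to L_{\lambda'}$ be a $\bar k$-isomorphism, and mark the data belonging to $\lambda'$ with a prime. Every rational map from an abelian variety to $C$ is constant. Hence $C(L_\lambda)=C(F^\pf)$. So $F^\pf$ is the algebraic closure in $L_\lambda$ of the subfield generated by $\bar k$ and all points of $C(L_\lambda)$. The same holds for $\lambda'$, and so $\rho$ restricts to an automorphism $\rho_0$ of $F^\pf$.

A rational map between abelian varieties is a homomorphism followed by a translation. Applying this to Frobenius twists, we see that $\rho$ is given by a translation and an isomorphism of perfect group schemes between $A_{\lambda'}^\pf$ and $\rho_0^*A_\lambda^\pf$. Over $\bar F$ this isomorphism respects isotypic components. For reasons of dimension it matches $(E_j')^{n_j}$ with $\rho_0^*E_j^{n_j}$.

The group of homomorphisms from $(E_j')^\pf$ to $\rho_0^*E_j^\pf$ embeds into $\End((E_j')^\pf)=\Zb$, so it has a generator $\phi$. Our isomorphism is a matrix of multiples of $\phi$, so $\phi$ is injective on points. It is therefore a power of Frobenius, up to isomorphism. Comparing $j$-invariants gives
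\[ \rho(P_j)=(P_j')^{p^{e_j}}\quad\text{for some }e_j\in\Zb. \]
In particular $\rho(u)=u^{p^{e_1}}$. Let $\rho^\flat$ be the composite of $\rho$ with $x\mapsto x^{p^{-e_1}}$, so that $\rho^\flat(u)=u$. For each $i$ there are $q,q'\in p^{\Zb}$ with
\[ u-\rho^\flat(a_i)=u^q-(a_i')^q,\qquad u^r-\rho^\flat(a_i)=u^{r'q'}-(a_i')^{q'}. \]
Subtracting, we find that $u^r-u-u^{r'q'}+u^q$ is algebraic over $\bar kF_0$. Now $u$ is transcendental over that field, and $r,r'>1$ are prime to $p$. This forces $q=q'=1$ and $r=r'$. Hence $\rho^\flat(a_i)=a_i'$ for all $i$. The case $i=0$ proves (2).

(3) Take $\lambda'=\lambda$. Frobenius commutes with all field automorphisms, so $\rho\mapsto\rho^\flat$ is a homomorphism. It takes values in the group $\Delta$ of automorphisms of $L_\lambda$ which preserve $F^\pf$ and fix $F_2=k_0(a_0,\dots,a_m,u)$ pointwise. Since $A_\lambda$ is defined over $F_2$,
\[ \Delta=\big(A_\lambda(F^\pf)\rtimes\Aut(A_\lambda^\pf)\big)\rtimes\Aut(F^\pf/F_2). \]
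The last factor acts trivially on $\Aut(A_\lambda^\pf)$, because the automorphisms in \eqref{aut} are defined over $F_2$. So $\Delta$ projects onto $\Aut(A_\lambda^\pf)$, and then onto $\GL_N(\Oo)$. For $\rho\in\GL_N(\Oo)$ we have $\rho^\flat=\rho$, and the projection returns $\rho$.
\end{proof}

\section{Proof of the first theorem}

\begin{theorem}\label{thm1}
Let $k$ be any field, $\kappa=\max(|k|,\aleph_0)$, and $\Oo$ a positive order. Let $\mathbf{K}$ be either $K(\Var_k)$ or $K(\Var_k)[\Gm^{-1}]$.
\begin{enumerate}
\item For $N\geq1$, a wedge of $\kappa$ copies of $\Si\BGL_N(\Oo)$ is a retract of $\mathbf{K}$.
\item For $n\geq1$, the space $\tau_{\leq n}\BGL(\Oo)^+$ is a retract of $\tau_{\leq n}\Omega^\infty\mathbf{K}$. In particular $K_n(\Oo)$ is a direct summand of $\pi_n\mathbf{K}$.
\item The spectrum $K(\Oo)\otimes\Qb$ is a retract of $\mathbf{K}\otimes\Qb$.
\end{enumerate}
\end{theorem}
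\begin{proof}
(1) By Proposition \ref{rigid}(2) there is a set $I$ of $\kappa$ pairs $\lambda$ for which the $L_\lambda$ are pairwise non-isomorphic. These fields are non-uniruled and have the same transcendence degree. Consider the composite
\[ \bigvee_I\Si\BGL_N(\Oo)\xrightarrow{(i_\lambda)}\mathbf{K}\xrightarrow{\ \mu\ }\bigvee_{\lambda\in I}\Si B\!\Aut(L_\lambda)\longrightarrow\bigvee_I\Si\BGL_N(\Oo). \]
Here we have discarded the other summands of the target of $\mu$, and the last map comes from Proposition \ref{rigid}(3). By Theorem \ref{thm2}, the composite restricts on each summand to the inclusion of that summand. So it is homotopic to the identity.

(2) Put $Y=\BGL(\Oo)^+$ and $Q=\Omega^\infty\Sigma^\infty$. The ring $\Oo$ is finite over $\Zb$, so it has finite stable rank. By homological stability \cite{vdk}, for large $N$ the map $\BGL_N(\Oo)\to Y$ is an isomorphism on integral homology in degrees at most $n+1$. By the Hurewicz theorem for spectra,
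\[ \tau_{\leq n}Q\BGL_N(\Oo)\simeq\tau_{\leq n}QY. \]
The left side is a retract of $\tau_{\leq n}\Omega^\infty\mathbf{K}$ by (1). Since $Y$ is an infinite loop space, it is a retract of $QY$. Combining the two retractions proves (2).

(3) A rational spectrum is a sum of Eilenberg--MacLane spectra, so it suffices to compare the dimensions of the rational homotopy groups. In positive degrees use (2). In degree zero, $K_0(\Oo)$ is countable and $\pi_0\mathbf{K}$ has infinite rank by (1).
\end{proof}

\begin{corollary}\label{cor}
For $n\geq1$ and every finitely generated abelian group $P$, the group $P^{\oplus\kappa}$ is a direct summand of $K_n(\Var_k)$. For all $n\geq0$ the rank of $K_n(\Var_k)$ is $\kappa$.
\end{corollary}
\begin{proof}
Let $\Oo$ be a finite product of copies of $\Zb[\sqrt2]$ and of rings of cyclotomic integers, chosen so that $\Zb^{n-1}\times P$ is a direct factor of $\GL_1(\Oo)$. The top cell of a torus splits off stably. So $\Sigma^{n-1}\Sigma^\infty BP$ is a retract of $\Si\BGL_1(\Oo)$. Its $n$th homotopy group is $P$, and Theorem \ref{thm1}(1) gives the first assertion. That theorem also makes $\Zb^{\oplus\kappa}$ a summand of $K_0(\Var_k)$. Thus every rank is at least $\kappa$.

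For the upper bound, the groupoids in Campbell's $S$-construction have skeleta of cardinality at most $\kappa$. Its realisation is therefore equivalent to a CW complex with at most $\kappa$ cells, and $|K_n(\Var_k)|\leq\kappa$.
\end{proof}

\section{Inverting an abelian variety}

\begin{theorem}\label{thm3}
Let $A$ be a non-zero abelian variety over a field $k$, and suppose that $\Oo=\End(A)$ equals $\End(A_{\bar k}^\pf)$. Then $\Si\BGL(\Oo)$ is a retract of $K(\Var_k)[A^{-1}]$, and $\BGL(\Oo)^+$ is a retract of $\Omega^\infty K(\Var_k)[A^{-1}]$.
\end{theorem}
\begin{proof}
As in \cite{bg}, the actions of $\GL_N(\Oo)$ on $A^N$ give a map of telescopes
\[ i\colon\Si\BGL(\Oo)\to K(\Var_k)[A^{-1}]. \]
To construct a retraction we base change to $\bar k$. By Proposition \ref{finite}(3) and the naturality in Lemma \ref{trace}, the map $\nu$ intertwines $\times A$ with $A_!$. It therefore induces a map from $K(\Var_k)[A^{-1}]$ to the suspension spectrum of the telescope of $A_!\colon\Gc\to\Gc$. Project to the component which contains $h_{A^N}$ at stage $N$. This component is the classifying space of $\colim_N\Aut_\Rc(A^N)$.

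The functor $\Theta(\Omega)=A(\Omega)$ satisfies the hypothesis of Lemma \ref{test}. So $\Theta^\sharp$ is a presheaf of left $\Oo$-modules on $\Rc$. The module $\Theta^\sharp(A^N)$ injects into $A(L_{A^N})=A(\bar k)\oplus\Oo^N$. The injection is bijective, since all these elements are given by morphisms $A^N\to A$. The submodule $A(\bar k)$ is pulled back from the terminal object of $\Rc$, so it is preserved by $\Aut_\Rc(A^N)$. The action on the quotient $\Oo^N$ defines a homomorphism
\[ \Aut_\Rc(A^N)\to\GL_N(\Oo), \]
which is the identity on $\GL_N(\Oo)$. These homomorphisms are compatible with $\times A$, because the two projections from $X\times A$ are natural in $X\in\Rc$. We obtain a map
\[ r\colon K(\Var_k)[A^{-1}]\to\Si\BGL(\Oo). \]

The map $\epsilon_{A^N}$ is an equivalence, by Proposition \ref{finite}(2). So by Lemma \ref{trace}, the restriction of $r\circ i$ to each $\Si\BGL_N(\Oo)$ is the canonical map. Hence $r\circ i$ is the identity on homotopy groups, which proves the first assertion. The second follows because the infinite loop space $\BGL(\Oo)^+$ is a retract of $Q(\BGL(\Oo)^+)\simeq Q\BGL(\Oo)$.
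\end{proof}

\end{document}
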